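# The Souslin hypothesis at a Mahlo cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jensen proved that in $L$, a regular uncountable cardinal carries no Souslin tree iff it is weakly compact, and the known models of a higher Souslin hypothesis all start from at least a weakly compact cardinal. We show that weak compactness is not needed. Every Mahlo cardinal may be forced to remain Mahlo and to carry no Souslin tree, and under GCH this can be done preserving cofinalities and GCH.

It follows that the existence of a strongly inaccessible cardinal that has a diamond sequence but no Souslin tree is equiconsistent with the existence of a Mahlo cardinal. In particular, a question of Brodsky and Rinot is answered from the optimal hypothesis.

## 1. Introduction

A *$\kappa$-Souslin tree* is a tree of size $\kappa$ with neither a chain nor an antichain of size $\kappa$. The *$\kappa$-Souslin hypothesis* $\mathsf{SH}_\kappa$ asserts that there is no such tree. Solovay and Tennenbaum [ST71] proved that $\mathsf{SH}_{\aleph_1}$ is consistent relative to ZFC. The study of the higher cases has been guided by the following theorem.

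**Fact 1.1** (Jensen, [Jen72]). *If $V=L$, then for every regular uncountable $\kappa$, $\mathsf{SH}_\kappa$ holds iff $\kappa$ is weakly compact.*

Does this theorem reveal the consistency strength of $\mathsf{SH}_\kappa$ for $\kappa>\aleph_1$? For Aronszajn trees, the corresponding question has an affirmative answer.

**Fact 1.2** (Todorcevic, [Tod87]). *If a regular uncountable cardinal $\kappa$ is not weakly compact in $L$, then $\square(\kappa)$ holds and there is a $\kappa$-Aronszajn tree.*

For Souslin trees, the evidence has pointed the same way.

▶ The models of $\mathsf{SH}_{\aleph_2}$ due to Mitchell and Silver [Mit72] and to Laver and Shelah [LS81] use a weakly compact cardinal.

▶ If $2^\lambda=\lambda^+$ and $\mathsf{SH}_{\lambda^{++}}$ both hold, then $\lambda^{++}$ is inaccessible in $L$ [SS82], and even Mahlo in $L$ when $\lambda$ is uncountable [LR19]. The latter paper records the general belief that the correct bound is a weakly compact cardinal.

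▶ Rinot [Rin17] confirmed this belief for all successor cardinals under GCH. If GCH and $\mathsf{SH}_{\lambda^+}$ hold for an uncountable $\lambda$, then $\lambda^+$ is weakly compact in $L$.

▶ For $\kappa$ strongly inaccessible, Brodsky and Rinot [BR21] obtained Souslin trees from very weak hypotheses (see also the survey [BRY24]). They asked [BR21, Question 7.2] whether $\square(\kappa)+\diamondsuit(\kappa)$ entails $\mathrm P^-(\kappa,2,{\sqsubseteq},1,\{\kappa\},2)$, or at least the weaker instance $\mathrm P^-(\kappa,\kappa,{\sqsubseteq},1,\{\kappa\},\kappa)$ of their proxy principle. An affirmative answer would extend Rinot's lower bound to inaccessible cardinals that carry a diamond sequence.

### 1.1. The main results

We prove that at inaccessible cardinals the expected lower bound is false.

**Theorem A.** *Suppose that $\kappa$ is a Mahlo cardinal. Then there is a forcing extension in which $\kappa$ is Mahlo, $\diamondsuit(\kappa)$ holds, and there are no $\kappa$-Souslin trees. If GCH holds, then the forcing preserves all cofinalities and GCH.*

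The theorem applies to every Mahlo cardinal, including the first Mahlo cardinal of $L$. That cardinal is not weakly compact in any inner or outer model of the extension. So Theorem A is out of reach of methods that destroy weak compactness in a way that can later be undone, as in [Kun78]. As far as we know, it provides the first model of $\mathsf{SH}_\kappa$ for a regular $\kappa>\aleph_1$ from less than a weakly compact cardinal.

**Theorem B.** *The following are equiconsistent:*

1. *There is a Mahlo cardinal.*
2. *GCH holds, and there is a Mahlo cardinal $\kappa$ satisfying $\square(\kappa)+\diamondsuit(\kappa)+\mathsf{SH}_\kappa$.*
3. *There is a strongly inaccessible $\kappa$ satisfying $\diamondsuit(\kappa)+\mathsf{SH}_\kappa$.*
4. *There is a strongly inaccessible $\kappa$ at which $\diamondsuit(\kappa)$ holds and $\mathrm P^-(\kappa,\kappa,{\sqsubseteq},1,\{\kappa\},\kappa)$ fails.*

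In the model of Clause (2), both parts of [BR21, Question 7.2] have a negative answer. The same construction also yields the Souslin hypothesis at the continuum.

**Theorem C.** *If a Mahlo cardinal is consistent, then so is the conjunction of Martin's Axiom, "$2^{\aleph_0}$ is weakly Mahlo", and $\mathsf{SH}_{2^{\aleph_0}}$.*

### 1.2. The method

We would like to add, $\kappa^+$ many times, a subset of $\kappa\times\kappa$ that is almost disjoint from every earlier set whose vertical sections have bounded size. The natural poset is a form of almost disjoint forcing [JS70]. At a weakly compact cardinal its side conditions have limits, just as in Miller's compactness argument for eventually different forcing [Mil81]. At a Mahlo cardinal such limits exist only locally, below each inaccessible $\delta<\kappa$.

For a single step, the missing limits can be replaced by promises, as in Jensen's proof of the consistency of $\mathrm{CH}+\mathsf{SH}_{\aleph_1}$ ([DJ74]; see also [AS85]). In an iteration, however, the promises would have to concern infinitely many coordinates at once.

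So we do not iterate. Our conditions are infinitary formulas describing the whole generic sequence, a device that goes back to Bukovský [Buk73]. Which formulas count as consistent is decided by games of length less than $\kappa$. We then show that at each suitable inaccessible $\delta<\kappa$, these decisions are exactly those made by a version of the Cohen forcing $\mathrm{Add}(\delta,\delta^+)$. The idea of verifying a global property through closed forcing at the inaccessibles below a Mahlo cardinal comes from Harrington and Shelah [HS85].

### 1.3. Conventions and notation

Throughout, $\kappa$ is a regular uncountable cardinal, and from Section 3 until the end of Subsection 6.2 it is Mahlo. "Inaccessible" means strongly inaccessible. For $Z\subseteq\kappa\times\kappa$ and $\alpha<\kappa$, write $Z(\alpha):=\{i\mid(\alpha,i)\in Z\}$. We say that $Z$ has *width* $\le\mu$ iff $|Z(\alpha)|\le\mu$ for all $\alpha$. Stronger forcing conditions are smaller.

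## 2. How to kill all Souslin trees at once

The principle we shall force makes no mention of trees. It denies the existence of a strong kind of *onto* colouring (cf. [IR21]).

**Definition 2.1.** The *evasion principle* $\mathsf{Ev}(\kappa)$ asserts the following. For every cardinal $\mu<\kappa$ and every $c:[\kappa]^2\to[\kappa]^{\le\mu}$, there are cofinal sets $A,B\subseteq\kappa$ and a function $e:A\to\kappa$ such that, for every $\alpha\in A$:

- $e(\alpha)<\alpha$, and
- $e(\alpha)\notin c(\alpha,\beta)$ for every $\beta\in B$ above $\alpha$.

**Fact 2.2** (Kurepa; see [Kan03, Proposition 7.9]). *If $\nu<\kappa$, then every tree of height $\kappa$ whose levels have size $<\nu$ has a cofinal branch.*

**Lemma 2.3.** *$\mathsf{Ev}(\kappa)$ implies $\mathsf{SH}_\kappa$.*

*Proof.* Suppose that $T$ is a $\kappa$-Souslin tree. By passing to the nodes that have $\kappa$ many extensions, we may assume that every node has extensions at all higher levels. Apply Fact 2.2 to the cones of $T$ to get an increasing sequence $\langle\lambda_\alpha\mid\alpha<\kappa\rangle$ such that every node of $T_{\lambda_\alpha}$ has at least $|\alpha|$ extensions in $T_{\lambda_{\alpha+1}}$. Fix $d_\alpha:T_{\lambda_{\alpha+1}}\to\kappa$ that attains every value less than $\alpha$ above every node of $T_{\lambda_\alpha}$.

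For each $\beta<\kappa$, pick $y_\beta\in T_{\lambda_\beta}$. For $\alpha<\beta$, set
$$c(\alpha,\beta):=\{d_\alpha(y_\beta\restriction\lambda_{\alpha+1})\},$$
where $y\restriction\lambda$ denotes the node at level $\lambda$ below or equal to $y$. Let $A,B,e$ be given by $\mathsf{Ev}(\kappa)$. For $\beta\in B$, let $\alpha_\beta:=\min(A\setminus\beta)$, and pick $z_\beta\in T_{\lambda_{\alpha_\beta+1}}$ above $y_\beta$ with $d_{\alpha_\beta}(z_\beta)=e(\alpha_\beta)$.

If $\beta,\beta'\in B$ and $\alpha_\beta<\beta'$, then $z_\beta\ne y_{\beta'}\restriction\lambda_{\alpha_\beta+1}$, so $z_\beta$ and $z_{\beta'}$ are incomparable. Thus a sparse enough cofinal subset of $B$ indexes an antichain of size $\kappa$, a contradiction. ∎

**Lemma 2.4.** *$\mathsf{Ev}(\kappa)$ is preserved by every $\nu$-cc forcing with $\nu<\kappa$.*

*Proof.* Every $c:[\kappa]^2\to[\kappa]^{\le\mu}$ in the extension is pointwise covered by a ground model function whose values have size at most $\max\{\mu,\nu,\aleph_0\}$. Apply $\mathsf{Ev}(\kappa)$ to the latter. ∎

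## 3. Interlude: A game

We aim to add a sequence $\langle K_j\mid j<\kappa^+\rangle$ of subsets of $\kappa\times\kappa$. A condition in the natural iteration would put a small set of points into $K_j$, and would name a set of bounded width to be kept out of $K_j$. A *pattern* records the points and the bound, but forgets the names.

**Definition 3.1.** A *pattern* is a pair $w=(s_w,\mu_w)$, where $\mu_w<\kappa$ is an infinite cardinal and $s_w$ is a function from a set $a_w\in[\kappa^+]^{<\kappa}$ to $[\kappa\times\kappa]^{<\kappa}$. Two patterns $w,v$ *agree* iff $s_w\cup s_v$ is a function.

**Definition 3.2.** An *arena* is a set $\Lambda$ of *tokens*, together with a pattern $w_t$ for each $t\in\Lambda$. We write $s_t,a_t,\mu_t$ for the components of $w_t$.

The *game* on $\Lambda$ has one round for each $j\in\bigcup_{t\in\Lambda}a_t$, played in increasing order. In round $j$:

- Player I plays, for each $t$ with $j\in a_t$, a set $Z_{t,j}\subseteq\kappa\times\kappa$ of width $\le\mu_t$ that is disjoint from $s_t(j)$. For the other tokens we put $Z_{t,j}:=\emptyset$.
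- Player II replies with an arbitrary set $K_j\subseteq\kappa\times\kappa$.

A token $t$ *survives* the play iff $s_t(j)\subseteq K_j$ and $Z_{t,j}\cap K_j=\emptyset$ for all $j\in a_t$.

**Definition 3.3.** A pattern $w$ *excludes* a set $E$ of patterns iff the following holds for every $E_0\in[E]^{<\kappa}$. Consider the arena consisting of a token $*$ of pattern $w$ and, for each $v\in E_0$, one more token of pattern $v$. Then Player I has a strategy in this arena ensuring that if $*$ survives, no other token does.

**Definition 3.4.** *Formulas* are generated as follows.

- For $j<\kappa^+$ and $x\in\kappa\times\kappa$, there is an atomic formula $\mathsf k(j,x)$, read "$x\in K_j$".
- For every set $\Psi$ of at most $\kappa$ formulas, there is a formula $\operatorname{nor}\Psi$, read "no member of $\Psi$ holds".

We abbreviate $\neg\varphi:=\operatorname{nor}\{\varphi\}$, $\bigvee\Psi:=\neg\operatorname{nor}\Psi$ and $\bigwedge\Psi:=\operatorname{nor}\{\neg\psi\mid\psi\in\Psi\}$.

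By recursion, attach to each formula $\varphi$ a set of patterns $[\varphi]$:

- $[\mathsf k(j,x)]:=\{w\mid j\in a_w\ \&\ x\in s_w(j)\}$;
- $[\operatorname{nor}\Psi]:=\{w\mid w\text{ excludes }E_\Psi\}$, where $E_\Psi:=\bigcup_{\psi\in\Psi}[\psi]$.

A formula $\varphi$ is *consistent* iff $[\varphi]\ne\emptyset$.

Note that each formula mentions only boundedly many indices $j<\kappa^+$. The next lemma is our substitute for weak compactness.

**Lemma 3.5** (Compactness). *If $w\in[\bigwedge_{\gamma<\beta}\chi_\gamma]$ for every $\beta<\kappa$, then $w\in[\bigwedge_{\gamma<\kappa}\chi_\gamma]$.*

*Proof.* Every subset of $\bigcup_{\gamma<\kappa}[\neg\chi_\gamma]$ of size less than $\kappa$ is included in $\bigcup_{\gamma<\beta}[\neg\chi_\gamma]$ for some $\beta<\kappa$. ∎

At this point it is not even clear that consistency respects the rules of propositional logic. The next two sections establish this, after a preparation of the universe.

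## 4. From strategies to Cohen forcing

### 4.1. The preparation

**Lemma 4.1.** *There is a forcing extension $W$ in which $\kappa$ is Mahlo and the following holds.*

*$(\dagger)$ For every inaccessible $\delta<\kappa$ and every set $x$ of at most $\delta$ ordinals, there are an inner model $U\ni x$ and a filter $H$ that is $\mathrm{Add}(\delta,\delta^+)$-generic over $U$, such that $U$ is closed under ${<}\delta$-sequences and $U[H]$ is closed under $2^\delta$-sequences.*

*Under GCH, cofinalities and GCH are preserved.*

*Proof.* Let $W:=V[G]$ be the extension by the Easton-support iteration of length $\kappa$ that forces with $\mathrm{Add}(\delta,\delta^+)$ at each inaccessible $\delta<\kappa$. It is standard (see [Cum10]) that this iteration is $\kappa$-cc, preserves inaccessibles, and under GCH preserves cofinalities and GCH. In particular, $\kappa$ remains Mahlo.

Given $\delta$, write $V[G_{\delta+1}]=V[G_\delta][g]$. The rest of the iteration is closed up to the next inaccessible, so $V[G_{\delta+1}]$ is closed under $2^\delta$-sequences in $W$. By the $\delta^+$-cc of $\mathrm{Add}(\delta,\delta^+)$, $x$ belongs to $U:=V[G_\delta][g\restriction\zeta]$ for some $\zeta<\delta^+$. Let $H$ be the rest of $g$, reindexed. ∎

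*We now work in $W$. In particular, all the notions of Section 3 are computed there.*

Fix a sufficiently large regular cardinal $\theta$. Call $N\prec H_\theta$ *good* iff $\kappa\in N$, $\delta:=N\cap\kappa$ is an inaccessible cardinal less than $\kappa$, $|N|=\delta$, and ${}^{<\delta}N\subseteq N$. As $\kappa$ is Mahlo, every element of $H_\theta$ belongs to a good model.

For the rest of this section, fix a good $N$, and let $\delta:=N\cap\kappa$ and $I:=N\cap\kappa^+$. A pattern $w$ belongs to $N$ iff $\mu_w<\delta$, $a_w\in[I]^{<\delta}$, and all values of $s_w$ lie in $[\delta\times\delta]^{<\delta}$.

### 4.2. Charts

An *$N$-arena* is an arena with at most $\delta$ tokens, all of whose patterns lie in $N$. The *$N$-game* on it is played as in Definition 3.2, except that there is a round for every $j\in I$ and all moves are subsets of $\delta\times\delta$.

A *goal* is a formula built from the statements "$x\in K_j$" and "$x\in Z_{t,j}$", for $x\in\delta\times\delta$, $j\in I$ and $t\in\Lambda$, by applying $\operatorname{nor}$ to sets of size at most $\delta$. For example, "$t$ survives" is a goal. Player I *secures* a goal iff she has a strategy in the $N$-game all of whose plays satisfy it. We shall use two observations freely.

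- Suppose that a strategy in the original game ensures some property of the set of survivors. Then the same property can be ensured in the $N$-game, by ignoring the additional rounds and intersecting Player I's moves with $\delta\times\delta$.
- Strategies for disjoint arenas may be run side by side.

We shall let Cohen forcing generate the moves of Player II. Given an $N$-arena $\Lambda$, consider the following set of *requests*:
$$\Omega:=\{\mathrm{in}(x),\mathrm{out}(x)\mid x\in\delta\times\delta\}\cup\{\mathrm{guard}(t)\mid t\in\Lambda\}.$$
Given Player I's move $\langle Z_{t,j}\mid t\in\Lambda\rangle$ in round $j$, and a sequence $u$ of requests, define the *shadow* of $u$ and the set *accepted* by $u$:
$$\mathrm{sh}_j(u):=\{x\mid\mathrm{out}(x)\in\operatorname{Im}(u)\}\cup\bigcup\{Z_{t,j}\mid\mathrm{guard}(t)\in\operatorname{Im}(u)\},$$
$$\mathrm{ac}_j(u):=\{x\mid\exists\xi\,[u(\xi)=\mathrm{in}(x)\ \&\ x\notin\mathrm{sh}_j(u\restriction\xi)]\}.$$
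Whenever $u'$ end-extends $u$,
$$\mathrm{ac}_j(u)\subseteq\mathrm{ac}_j(u')\quad\text{and}\quad\mathrm{ac}_j(u')\cap\mathrm{sh}_j(u)\subseteq\mathrm{ac}_j(u).\tag{$\star$}$$

Let $\mathbb C$ consist of all functions from a member of $[\delta^+]^{<\delta}$ to ${}^{<\delta}\Omega$, ordered by coordinatewise end-extension. For $\zeta\notin\operatorname{dom}(q)$, we read $q(\zeta)$ as the empty sequence. The poset $\mathbb C$ is equivalent to $\mathrm{Add}(\delta,\delta^+)$, and the coordinatewise union of a decreasing sequence of length less than $\delta$ is a condition. Let $\mathbb C_\zeta$ be the restriction of $\mathbb C$ to the coordinates below $\zeta$, and let $\dot c_\zeta:\delta\to\Omega$ name the generic sequence at coordinate $\zeta$.

**Definition 4.2.** A *chart* on $\Lambda$ consists of a strictly increasing sequence $\langle\zeta_j\mid j\in I\rangle$ of ordinals below $\delta^+$ and, for each $j\in I$, $\mathbb C_{\zeta_j}$-names $\langle\dot Z_{t,j}\mid t\in\Lambda\rangle$ that are forced to form a legal move in round $j$ of the $N$-game.

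The chart determines names $\dot K_j:=\mathrm{ac}_j(\dot c_{\zeta_j})$, and hence a *generic play* of the $N$-game.

For a fixed $u\in{}^{<\delta}\Omega$, both $\mathrm{sh}_j(u)$ and $\mathrm{ac}_j(u)$ are given by $\mathbb C_{\zeta_j}$-names. Moreover, there is $\mu<\delta$ such that $\mathrm{sh}_j(u)$ is forced to have width $\le\mu$.

The next lemma is the only place where the preparation is used.

**Lemma 4.3.** *If Player I secures a goal $\Gamma$ on an $N$-arena $\Lambda$, then there is a chart on $\Lambda$ whose generic play is forced to satisfy $\Gamma$.*

*Proof.* We may assume that $\Lambda\subseteq\delta$. Code $I$, the arena and $\Gamma$ by a set of at most $\delta$ ordinals, and let $U,H$ be given by $(\dagger)$. Then $U$ computes $\delta^+$ and $\mathbb C$ correctly.

A strategy for Player I is a function of the earlier moves of Player II, of which there are at most $2^\delta$ sequences. So a strategy securing $\Gamma$ belongs to $U[H]$, and secures $\Gamma$ there. By homogeneity, there is a $\mathbb C$-name $\dot\sigma\in U$ that is forced over $U$, by every condition, to be a strategy securing $\Gamma$.

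Work in $U$, by recursion on $j\in I$. Suppose that $\zeta_k$ and $\dot K_k$ have been defined for all $k\in I\cap j$. The reply of $\dot\sigma$ to $\langle\dot K_k\mid k\in I\cap j\rangle$ is coded by a subset of $\Lambda\times\delta\times\delta$. By the $\delta^+$-cc, it is forced to be given by $\mathbb C_{\zeta_j}$-names $\langle\dot Z_{t,j}\mid t\in\Lambda\rangle$, for some $\zeta_j<\delta^+$ above all the earlier $\zeta_k$. Put $\dot K_j:=\mathrm{ac}_j(\dot c_{\zeta_j})$.

Over $U$, it is forced that the generic play follows $\dot\sigma$, so that it is legal and satisfies $\Gamma$. A filter generic over $W$ is generic over $U$, and these two properties are upward absolute. So they are forced over $W$ as well. ∎

### 4.3. From charts back to strategies

Fix a chart on an $N$-arena $\Lambda$.

**Definition 4.4.** A condition $q\in\mathbb C$ *has pattern* $w$ iff:

- $w\in N$ and $a_w=\{j\in I\mid\zeta_j\in\operatorname{dom}(q)\}$;
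- for every $j\in a_w$, $q$ forces that $\mathrm{ac}_j(q(\zeta_j))=s_w(j)$ and that $\mathrm{sh}_j(q(\zeta_j))$ has width $\le\mu_w$.

**Lemma 4.5.** *The conditions that have a pattern are dense in $\mathbb C$.*

*Proof.* Given $q_0$, choose a decreasing sequence $\langle q_n\mid n<\omega\rangle$ such that $q_{n+1}$ decides $\mathrm{ac}_j(q_n(\zeta_j))$ whenever $\zeta_j\in\operatorname{dom}(q_n)$. This is possible because $\mathbb C$ is ${<}\delta$-closed. The union $q$ of the sequence decides each $\mathrm{ac}_j(q(\zeta_j))=\bigcup_n\mathrm{ac}_j(q_n(\zeta_j))$, and these values define $s_w$. Take $\mu_w<\delta$ above the lengths of the sequences in $q$ and above $\mu_t$ for each token $t$ that occurs in $q$. ∎

**Lemma 4.6** (Simulation). *Suppose that $q$ has pattern $w$ and $L\in[\Lambda]^{<\delta}$. Consider the game of Definition 3.2 on the arena consisting of $L$ and one more token $*$ of pattern $w$. Then Player I has a strategy with the following property. After every play in which $*$ survives, there is $m\le q$ forcing that every $t\in L$ which survived that play also survives the generic play.*

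*Proof.* Let $D$ be the union of all the values of $s_w$ and of $s_t$ for $t\in L$. Then $D\in[\delta\times\delta]^{<\delta}$, and the game has fewer than $\delta$ rounds.

Player I maintains a condition $m$. It starts as $q$ and decreases during the play, with unions taken at limits. At the beginning of round $j$, it will coincide with $q$ on all coordinates $\ge\zeta_j$. In round $j$ she proceeds as follows.

▶ She extends $m$ below $\zeta_j$ so as to decide $D\cap\mathrm{sh}_j(q(\zeta_j))$ and $D\cap\dot Z_{t,j}$ for all $t\in L$. She plays the decided values
$$Z_{t,j}:=D\cap\dot Z_{t,j}\qquad\text{and, if }j\in a_w,\qquad Z_{*,j}:=(D\cap\mathrm{sh}_j(q(\zeta_j)))\setminus s_w(j).$$
This is a legal move.

▶ After Player II replies with $K_j$, she appends to $m(\zeta_j)$ the requests $\mathrm{in}(x)$ for all $x\in D\cap K_j$, followed by the requests $\mathrm{guard}(t)$ for all $t\in L$. Call the resulting sequence $u_j$.

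Let $m$ be the final condition, and suppose that $*$ survives. We claim that $m$ forces $\mathrm{ac}_j(u_j)=D\cap K_j$ for every round $j$. If $j\notin a_w$, then $q(\zeta_j)$ is empty and this is clear. If $j\in a_w$, then $q(\zeta_j)$ accepts exactly $s_w(j)$, which is a subset of $D\cap K_j$. The remaining points of $D\cap K_j$ avoid $Z_{*,j}$, so they lie outside the shadow of $q(\zeta_j)$, and are accepted when requested.

Now suppose that $t\in L$ survives, and let $j\in a_t$. By $(\star)$, $m$ forces that $s_t(j)\subseteq D\cap K_j\subseteq\dot K_j$. As $\mathrm{guard}(t)$ occurs in $u_j$, $(\star)$ also shows that $m$ forces
$$\dot K_j\cap\dot Z_{t,j}\subseteq\mathrm{ac}_j(u_j)\cap\dot Z_{t,j}=K_j\cap Z_{t,j}=\emptyset.\qquad∎$$

**Corollary 4.7** (Merging). *Suppose that $q$ has pattern $w$, $L\in[\Lambda]^{<\delta}$, and the patterns $w$ and $w_t$ for $t\in L$ pairwise agree. Then some extension of $q$ forces that all tokens of $L$ survive.*

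*Proof.* Let $s:=s_w\cup\bigcup_{t\in L}s_t$, and let Player II play $K_j:=s(j)$ against the strategy of Lemma 4.6. By the rules of the game, every token survives. ∎

The empty condition has pattern $(\emptyset,\aleph_0)$, which agrees with every pattern. A token of this pattern always survives.

## 5. The forcing

### 5.1. Standard charts

Let $N$ be good, with $\delta$ and $I$ as before. For a formula $\varphi\in N$, define its *relativization* $\varphi^N$ by leaving atomic formulas unchanged and letting
$$(\operatorname{nor}\Psi)^N:=\operatorname{nor}\{\psi^N\mid\psi\in\Psi\cap N\}.$$
Then $\varphi^N$ is a statement about $\langle K_j\mid j\in I\rangle$, and so about the generic play of any chart. Relativization commutes with $\neg$, and it restricts conjunctions and disjunctions to their members in $N$.

The *standard arena* of $N$ consists of the following tokens:

- for every formula $\varphi\in N$ and every $w\in[\varphi]\cap N$, a token $t(\varphi,w)$ of pattern $w$;
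- if in addition $\varphi=\operatorname{nor}\Psi$, then for every $v\in E_\Psi\cap N$, a token $t(\varphi,w,v)$ of pattern $v$.

The *standard goal* says that no two tokens of the form $t(\varphi,w)$ and $t(\varphi,w,v)$ both survive. Player I secures it. Indeed, if $w\in[\operatorname{nor}\Psi]$, then $w$ excludes $E_\Psi$, while $|E_\Psi\cap N|<\kappa$. So she may run the strategies given by Definition 3.3 side by side, playing the empty set for the tokens of atomic formulas.

A chart is *standard* iff its arena includes the standard arena and it forces the standard goal. By Lemma 4.3, standard charts exist. The same lemma allows us to add at most $\delta$ further tokens with patterns in $N$, together with any goal that Player I secures alongside the standard one.

**Theorem 5.1.** *In every standard chart for $N$, the following hold for every formula $\varphi\in N$.*

1. *For every $w\in[\varphi]\cap N$, it is forced that if $t(\varphi,w)$ survives, then $\varphi^N$ holds.*
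2. *If $q$ has pattern $w$ and $q\Vdash\varphi^N$, then $w\in[\varphi]$.*

*Proof.* We prove both clauses by induction on $\varphi$.

▶ Suppose that $\varphi=\mathsf k(j,x)$. Clause (1) is immediate. For Clause (2), if $w\notin[\varphi]$, then $q$ forces that $x\notin\mathrm{ac}_j(q(\zeta_j))$. By $(\star)$, appending $\mathrm{out}(x)$ to $q(\zeta_j)$ forces $x\notin\dot K_j$.

▶ Suppose that $\varphi=\operatorname{nor}\Psi$.

(1) Otherwise, there are $\psi\in\Psi\cap N$ and a condition $q$ forcing both $\psi^N$ and the survival of $t(\varphi,w)$. By Lemma 4.5, we may assume that $q$ has a pattern $v$. By Clause (2) for $\psi$, $v\in[\psi]\cap N\subseteq E_\Psi\cap N$. So the token $t(\varphi,w,v)$ exists, and it has the same pattern as $q$. By Corollary 4.7, some extension of $q$ forces it to survive. This contradicts the standard goal.

(2) We must show that $w$ excludes $E_\Psi$. As $w$ and $E_\Psi$ belong to $N$, by elementarity it suffices to consider sets $E_0\in[E_\Psi]^{<\kappa}$ that belong to $N$. Such a set has size less than $\delta$ and is a subset of $N$. For each $v\in E_0$, choose $\psi_v\in\Psi\cap N$ with $v\in[\psi_v]$.

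Apply Lemma 4.6 to $q$ and $L:=\{t(\psi_v,v)\mid v\in E_0\}$. This provides a strategy for Player I in the arena of Definition 3.3. Suppose that $*$ and some $t(\psi_v,v)$ both survive a play by this strategy. Then some $m\le q$ forces that $t(\psi_v,v)$ survives. By Clause (1) for $\psi_v$, $m\Vdash\psi_v^N$. This contradicts $q\Vdash\varphi^N$, so the strategy is as required. ∎

**Corollary 5.2.** *For every good $N$, every standard chart for $N$, and every formula $\varphi\in N$, the formula $\varphi$ is consistent iff some condition forces $\varphi^N$.*

*Proof.* If $\varphi$ is consistent, then by elementarity there is $w\in[\varphi]\cap N$. By Corollary 4.7, some condition forces $t(\varphi,w)$ to survive, and Theorem 5.1(1) applies. The converse follows from Lemma 4.5 and Theorem 5.1(2). ∎

**Corollary 5.3.** *If $w\in[\varphi]$ and $v\in[\psi]$ agree, then $\varphi\wedge\psi$ is consistent.*

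*Proof.* Take a standard chart for a good model containing $\varphi,\psi,w,v$. By Corollary 4.7, some condition forces both $t(\varphi,w)$ and $t(\psi,v)$ to survive. Now apply Theorem 5.1(1) and Corollary 5.2. ∎

### 5.2. The Boolean algebra

Write $\varphi\le\psi$ iff $\varphi\wedge\neg\psi$ is inconsistent. By Corollary 5.2, for any standard chart for any good $N$ containing $\varphi$ and $\psi$,
$$\varphi\le\psi\iff{}\Vdash\varphi^N\to\psi^N.\tag{$\star\star$}$$
Any finitely many formulas lie in a single good model. Therefore $\le$ is a preorder, and its quotient is a nontrivial Boolean algebra $\mathbb B$ under the operations $\neg,\wedge,\vee$. Its nonzero elements are the classes of the consistent formulas, and $|\mathbb B|\le2^\kappa$. We identify formulas with their classes.

**Lemma 5.4.** *$\mathbb B$ is complete and $\kappa^+$-cc. For every set $\Psi$ of at most $\kappa$ formulas, $\bigvee\Psi$ is the supremum of $\Psi$.*

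*Proof.* Given $\psi\in\Psi$, apply $(\star\star)$ to a model containing $\psi$ and $\Psi$ to see that $\psi\le\bigvee\Psi$. Given an upper bound $\chi$ of $\Psi$, take a good $N$ containing $\chi$ and $\Psi$. Then $\psi^N\to\chi^N$ is forced for every $\psi\in\Psi\cap N$, so $\bigvee\Psi\le\chi$. Thus $\mathbb B$ is $\kappa^+$-complete.

Given consistent formulas $\langle\varphi_\xi\mid\xi<\kappa^+\rangle$, pick $w_\xi\in[\varphi_\xi]$. Since $\kappa^{<\kappa}=\kappa$, a $\Delta$-system argument yields $\xi<\xi'$ such that $w_\xi$ and $w_{\xi'}$ agree. By Corollary 5.3, $\varphi_\xi\wedge\varphi_{\xi'}$ is consistent. So $\mathbb B$ is $\kappa^+$-cc, and hence complete. ∎

It follows that every statement of the forcing language of $\mathbb B$ has a formula for its Boolean value. For a generic $G\subseteq\mathbb B$, let $K_j:=\{x\mid\mathsf k(j,x)\in G\}$. By induction, a formula belongs to $G$ iff it is satisfied by $\langle K_j\mid j<\kappa^+\rangle$.

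**Lemma 5.5.** *$\mathbb B$ adds no sequences of ordinals of length less than $\kappa$.*

*Proof.* Let $\nu<\kappa$, let $\psi$ be consistent, and suppose that $\bigvee_{\alpha<\kappa}\varphi_{i,\alpha}=1$ for each $i<\nu$. By the $\kappa^+$-cc, it suffices to find $f:\nu\to\kappa$ such that $\chi_f:=\psi\wedge\bigwedge_{i<\nu}\varphi_{i,f(i)}$ is consistent.

Take a standard chart for a good $N$ containing these objects. Some condition forces $\psi^N$, and by $(\star\star)$, $\bigvee_{\alpha<\delta}\varphi_{i,\alpha}^N$ is forced for each $i<\nu$. As $\nu<\delta$ and $\mathbb C$ is ${<}\delta$-closed, there are $f:\nu\to\delta$ and a condition forcing $\psi^N$ and all of the $\varphi^N_{i,f(i)}$. Since ${}^{<\delta}N\subseteq N$, we have $f\in N$. By Corollary 5.2, $\chi_f$ is consistent. ∎

Consequently, $\mathbb B$ preserves all cofinalities and the inaccessibility of $\kappa$. If GCH holds, then $|\mathbb B|\le\kappa^+$, so $\mathbb B$ preserves GCH as well.

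**Lemma 5.6.** *$\mathbb B$ forces that $\kappa$ is Mahlo.*

*Proof.* Let $\psi$ be consistent, and let $\dot C$ be a name for a club in $\kappa$. For $\beta<\kappa$, let $\varphi_\beta$ be the conjunction of $\psi$ with a formula for "$\beta\in\dot C$". Fix a good $N$ containing $\psi$ and $\langle\varphi_\beta\mid\beta<\kappa\rangle$, let $\delta:=N\cap\kappa$, and put
$$\chi:=\bigwedge_{\alpha<\delta}\ \bigvee_{\alpha<\beta<\delta}\varphi_\beta.$$
Then $\chi\le\psi$, and $\chi$ forces that the inaccessible $\delta$ belongs to $\dot C$. So it suffices to prove that $\chi$ is consistent. Suppose not.

**Claim 5.6.1.** *Let $L$ be an arena having one token $t'(\varphi,w)$ of pattern $w$ for each $\varphi\in\{\varphi_\beta\mid\beta<\delta\}$ and each $w\in[\varphi]\cap N$. Then Player I has a strategy in the game on $L$ ensuring that the following set is bounded in $\delta$:*
$$X:=\{\beta<\delta\mid t'(\varphi_\beta,w)\text{ survives for some }w\}.$$

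*Proof.* Fix a standard chart for a good $N'$ containing $N$ and $\chi$. Then $N\subseteq N'$ and $|L|\le\delta<N'\cap\kappa$. Identify $t'(\varphi,w)$ with the token $t(\varphi,w)$ of this chart, and apply Lemma 4.6 to $L$ and the empty condition. By Theorem 5.1(1), after each play by the resulting strategy, some condition forces $\varphi_\beta^{N'}$ for all $\beta\in X$. If $X$ were cofinal in $\delta$, this condition would force $\chi^{N'}$, contradicting Corollary 5.2. ∎

Add the tokens of $L$ to the standard arena of $N$. By the claim and Lemma 4.3, there is a standard chart for $N$ forcing that $X$ is bounded in $\delta$.

Work in this chart, and let $\beta<\delta$. Any condition forcing $\varphi_\beta^N$ extends to one that has a pattern $w$. By Theorem 5.1(2), $w\in[\varphi_\beta]\cap N$. By Corollary 4.7, a further extension forces $t'(\varphi_\beta,w)$ to survive. Thus it is forced that $\varphi_\beta^N$ implies $\beta\in X$.

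However, $\psi\le\bigwedge_{\alpha<\kappa}\bigvee_{\alpha<\beta<\kappa}\varphi_\beta$. So by $(\star\star)$, a condition forcing $\psi^N$ forces that $X$ is cofinal in $\delta$. This is a contradiction. ∎

## 6. Departing from weak compactness

### 6.1. Evasion

**Lemma 6.1.** *For every $j<\kappa^+$, $\mathbb B$ forces that $K_j(\alpha)\cap\alpha\ne\emptyset$ for cofinally many $\alpha<\kappa$.*

*Proof.* Given $\beta<\kappa$, let
$$\rho:=\bigvee\{\mathsf k(j,(\alpha,i))\mid\beta\le\alpha<\kappa,\ i<\alpha\}.$$
Take a standard chart for a good $N$ containing $j$ and $\beta$. By $(\star\star)$, it suffices to show that every $q\in\mathbb C$ has an extension forcing $\rho^N$.

Let $\mu<\delta$ be an infinite cardinal bounding the width of $\mathrm{sh}_j(q(\zeta_j))$, and put $\alpha:=\max\{\beta,\mu^+\}$. Extend $q$ below $\zeta_j$ so as to force, for a specific $i<\alpha$, that $(\alpha,i)$ lies outside this shadow. Then append $\mathrm{in}((\alpha,i))$ to $q(\zeta_j)$. ∎

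**Theorem 6.2.** *$\mathbb B$ forces $\mathsf{Ev}(\kappa)$.*

*Proof.* Let $\psi$ be consistent, let $\mu<\kappa$ be an infinite cardinal, and let $\dot c$ be a name for a function from $[\kappa]^2$ to $[\kappa]^{\le\mu}$. For $\gamma<\kappa$, let $\dot Y_\gamma$ name the set $\{(\alpha,i)\mid\alpha<\gamma,\ i\in\dot c(\alpha,\gamma)\}$.

Let $\mathcal Z$ be the collection of all $z\in[\kappa\times\kappa]^{<\kappa}$ of width $\le\mu$, so that $|\mathcal Z|=\kappa$. For $\gamma<\kappa$ and $z\in\mathcal Z$, fix a formula $\tau_{\gamma,z}$ for "$\dot Y_\gamma=z$". By Lemma 5.5, $\bigvee_{z\in\mathcal Z}\tau_{\gamma,z}=1$ for every $\gamma$.

Fix $w\in[\psi]$. Choose $j<\kappa^+$ above $a_w$ and above all the indices mentioned in the formulas $\tau_{\gamma,z}$. For $\beta<\kappa$, put
$$\chi_\beta:=\bigvee\Big\{\tau_{\gamma,z}\wedge\bigwedge_{x\in z}\neg\mathsf k(j,x)\ \Big|\ \beta\le\gamma<\kappa,\ z\in\mathcal Z\Big\}.$$
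This formula says that $\dot Y_\gamma\cap K_j=\emptyset$ for some $\gamma\ge\beta$. Let $w^*$ be the pattern with $a_{w^*}=\{j\}$, $s_{w^*}(j)=\emptyset$ and $\mu_{w^*}=\mu$.

**Claim 6.2.1.** *For every $\beta<\kappa$, $w^*\in[\bigwedge_{\beta'<\beta}\chi_{\beta'}]$.*

*Proof.* Fix a good $N$ containing $\beta$ and all of the above objects. Add to its standard arena a token $t^*$ of pattern $w^*$.

By the choice of $j$, the truth values of the formulas $\tau_{\beta,z}^N$ for $z\in\mathcal Z\cap N$ are determined before round $j$ of the $N$-game. In that round, let Player I play $Z_{t^*,j}:=z$ for some $z\in\mathcal Z\cap N$ that makes $\tau^N_{\beta,z}$ true. If there is no such $z$, she plays the empty set. In this way she secures, alongside the standard goal, the goal
$$\Big(\bigvee_{z\in\mathcal Z\cap N}\tau^N_{\beta,z}\Big)\to\bigvee_{z\in\mathcal Z\cap N}\big(\tau^N_{\beta,z}\wedge z\subseteq Z_{t^*,j}\big).$$
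By Lemma 4.3, fix a standard chart forcing this goal. By $(\star\star)$, the hypothesis of the implication is forced as well.

Let $q$ be the condition with domain $\{\zeta_j\}$ and $q(\zeta_j):=\langle\mathrm{guard}(t^*)\rangle$. Then $q$ has pattern $w^*$, and by $(\star)$ it forces $\dot K_j\cap\dot Z_{t^*,j}=\emptyset$. Hence $q$ forces $\chi_{\beta'}^N$ for every $\beta'<\beta$, as witnessed by $\gamma:=\beta$. Now apply Theorem 5.1(2). ∎

By Lemma 3.5, $w^*\in[\chi]$, where $\chi:=\bigwedge_{\beta<\kappa}\chi_\beta$. As $j\notin a_w$, the patterns $w$ and $w^*$ agree. So by Corollary 5.3, $\psi\wedge\chi$ is consistent.

In any extension by a generic containing $\psi\wedge\chi$, the set $B:=\{\gamma<\kappa\mid Y_\gamma\cap K_j=\emptyset\}$ is cofinal in $\kappa$. By Lemma 6.1, so is $A:=\{\alpha<\kappa\mid K_j(\alpha)\cap\alpha\ne\emptyset\}$. For $\alpha\in A$, let $e(\alpha):=\min K_j(\alpha)$, so that $e(\alpha)<\alpha$. If $\gamma\in B$ is above $\alpha$, then $(\alpha,e(\alpha))\notin Y_\gamma$, that is, $e(\alpha)\notin c(\alpha,\gamma)$. As $\psi$ was arbitrary, we are done. ∎

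### 6.2. Diamond

**Lemma 6.3.** *$\mathbb B$ forces $\diamondsuit(\kappa)$.*

*Proof.* Fix $\pi:\kappa\to[\kappa]^{<\kappa}$ that attains each value $\kappa$ many times. In the extension, let $A_\alpha:=\pi(\min K_0(\alpha))\cap\alpha$ whenever $K_0(\alpha)\ne\emptyset$, and $A_\alpha:=\emptyset$ otherwise. We show that $\langle A_\alpha\mid\alpha<\kappa\rangle$ is a diamond sequence.

Let $\psi$ be consistent, let $\dot X$ name a subset of $\kappa$, and let $\dot C$ name a club in $\kappa$. Fix formulas $\xi_\beta$ and $\varphi_\beta$ for "$\beta\in\dot X$" and "$\beta\in\dot C$", respectively. Take a standard chart for a good $N$ containing these objects and $\pi$. It is forced that $\varphi^N_\beta$ holds for cofinally many $\beta<\delta$.

Start with $q_0\Vdash\psi^N$. Choose decreasing conditions $q_n$ and increasing ordinals $\alpha_n<\delta$ such that:

- every point $y$ for which $\mathrm{in}(y)$ occurs in $q_n(\zeta_0)$ lies in $\alpha_n\times\delta$;
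- $q_{n+1}$ forces $\varphi_{\alpha_n}^N$ and decides $\xi_\beta^N$ for all $\beta<\alpha_n$.

Let $q$ be the union of the $q_n$, let $\alpha:=\sup_n\alpha_n$, and let $x:=\{\beta<\alpha\mid q\Vdash\xi_\beta^N\}$. Then $x\in N$, so $\pi^{-1}\{x\}\cap\delta$ has size $\delta$.

Extend $q$ below $\zeta_0$ so as to force $(\alpha,i)\notin\mathrm{sh}_0(q(\zeta_0))$ for a specific $i<\delta$ with $\pi(i)=x$. Then append to $q(\zeta_0)$ the requests $\mathrm{out}((\alpha,i'))$ for all $i'<i$, followed by $\mathrm{in}((\alpha,i))$. As $q(\zeta_0)$ accepts no point of $\{\alpha\}\times\delta$, the resulting condition forces the relativization of
$$\psi\wedge\bigwedge_{n<\omega}\varphi_{\alpha_n}\wedge\bigwedge_{\beta\in x}\xi_\beta\wedge\bigwedge_{\beta\in\alpha\setminus x}\neg\xi_\beta\wedge\mathsf k(0,(\alpha,i))\wedge\bigwedge_{i'<i}\neg\mathsf k(0,(\alpha,i')).$$
This formula belongs to $N$, so it is consistent. It forces that $\alpha\in\dot C$ and $\dot X\cap\alpha=A_\alpha$. ∎

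### 6.3. Proofs of the main results

*Proof of Theorem A.* Pass to the model $W$ of Lemma 4.1 and force with $\mathbb B$. By Lemmas 5.6 and 6.3, $\kappa$ is Mahlo and $\diamondsuit(\kappa)$ holds. By Theorem 6.2 and Lemma 2.3, there are no $\kappa$-Souslin trees. Under GCH, both steps preserve cofinalities and GCH. ∎

*Proof of Theorem C.* Over the model just constructed, force Martin's Axiom and $2^{\aleph_0}=\kappa$ by the usual ccc iteration [ST71]. Then $\kappa$ is weakly Mahlo, and by Lemmas 2.4 and 2.3, $\mathsf{SH}_\kappa$ holds. ∎

For Theorem B, we need two more facts.

**Fact 6.4** (Brodsky–Rinot). *Suppose that $\kappa$ is inaccessible.*

1. *If $\mathrm P^-(\kappa,\kappa,{\sqsubseteq},1,\{\kappa\},\kappa)$ holds, then there is a $\kappa$-Souslin tree* [BR21, Theorems 5.13 and 6.8].
2. *If $\diamondsuit(S)$ holds for a nonreflecting stationary $S\subseteq\kappa$, then $\mathrm P^-(\kappa,\kappa,{\sqsubseteq},1,\{\kappa\},\kappa)$ holds* [BR21, Theorem 4.26 and Remark 4.11].

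**Fact 6.5** (Jensen; see [Dev84, Chapter VI]). *In $L$, there is a sequence $\langle C_\alpha\mid\alpha\text{ a singular limit ordinal}\rangle$ such that each $C_\alpha$ is a club in $\alpha$ of order type less than $\alpha$, and every accumulation point $\bar\alpha$ of $C_\alpha$ is singular and satisfies $C_{\bar\alpha}=C_\alpha\cap\bar\alpha$.*

*Proof of Theorem B.* Given (1), apply Theorem A over $L$ to the first Mahlo cardinal $\kappa$ of $L$. Since $\kappa$ is not weakly compact in $L$, Fact 1.2 yields $\square(\kappa)$ in the extension. This gives (2). Clearly (2) implies (3), and by Fact 6.4(1), (3) implies (4).

Finally, suppose that $\kappa$ is as in (4). We show that $\kappa$ is Mahlo in $L$. Otherwise, there is a club $D\subseteq\kappa$ of limit ordinals that are singular in $L$. For $\tau<\kappa$, let
$$S_\tau:=\{\alpha\in D\mid\operatorname{otp}(C_\alpha)=\tau\}.$$
No $S_\tau$ reflects. Indeed, let $\beta<\kappa$ have uncountable cofinality. If $\beta\notin D$, then $D\cap\beta$ is bounded in $\beta$. If $\beta\in D$, then at most one accumulation point of $C_\beta$ lies in $S_\tau$.

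By $\diamondsuit(\kappa)$, fix a sequence $\langle A_\alpha\mid\alpha<\kappa\rangle$ that guesses subsets of $\kappa\times\kappa$. By Fact 6.4(2), $\diamondsuit(S_\tau)$ fails for every $\tau$. So there are $X_\tau\subseteq\kappa$ and a club $D_\tau\subseteq\kappa$ such that $A_\alpha(\tau)\ne X_\tau\cap\alpha$ for all $\alpha\in S_\tau\cap D_\tau$.

Let $X:=\bigcup_{\tau<\kappa}\{\tau\}\times X_\tau$. Pick $\alpha\in D$ in the diagonal intersection of the $D_\tau$ with $A_\alpha=X\cap(\alpha\times\alpha)$. Then $\tau:=\operatorname{otp}(C_\alpha)$ is less than $\alpha$, so $\alpha\in S_\tau\cap D_\tau$ and $A_\alpha(\tau)=X_\tau\cap\alpha$. This is a contradiction. ∎

## 7. Some open problems

The lower bound in Theorem B uses $\diamondsuit(\kappa)$. Without that hypothesis, our results place the consistency strength between an inaccessible and a Mahlo cardinal.

**Question 7.1.** Suppose that $\kappa$ is inaccessible and $\mathsf{SH}_\kappa$ holds. Must $\kappa$ be Mahlo in $L$?

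Our construction does not apply to successor cardinals. The principle $\mathsf{Ev}(\lambda^+)$ fails, as witnessed by $c(\alpha,\beta):=\alpha$. Moreover, by [Rin17], the analogue of Theorem A is false at successor cardinals under GCH. Still, Theorem A shows that a higher Souslin hypothesis need not require a weakly compact cardinal, so it is natural to reconsider the expected strength of the Laver–Shelah theorem.

**Question 7.2.** Is $\mathrm{CH}+\mathsf{SH}_{\aleph_2}$ consistent relative to less than a weakly compact cardinal?
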